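\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\cM}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\disc}{\mathrm{disc}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
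\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\IA}{IA}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Monodromy of unramified $p$-covers]{The $p$-adic monodromy of
unramified $p$-covers of ordinary curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and let $P$ be a finite $p$-group with $d$
generators. We determine the integral $p$-adic monodromy group of the
universal \'etale $P$-cover of an ordinary curve of genus $g\geq d+2$
in characteristic $p$. An equivariant automorphism of the homology of
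the cover, relative to a fiber and compatible with the boundary map,
is a monodromy transformation if and only if its determinant in
$K_1(\Zp[P])$ is self-dual up to an element of $P$. The components of
the associated Igusa tower therefore form a torsor under the minus
part of the Whitehead group of $\Zp[P]$. We also compute, integrally
and in a stable range, every graded piece of the monodromy of the
universal ordinary curve on its pro-$p$ fundamental group. The
determinants are produced by wild inertia along the nonordinary
divisor, near a supersingular elliptic curve with one node.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:introduction}

What is the monodromy of the universal curve in characteristic $p$ at
the prime $p$ itself? At a prime $\ell\neq p$, the monodromy on first
cohomology is the symplectic group \cite{DM}. Hain proved over the
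complex numbers that it stays large on every divisor in genus at least
three \cite{HainDensity}, and Luo and Watanabe recently proved the
corresponding Zariski density in characteristic $p$ \cite{LW}. At
$\ell=p$ the local system exists only away from the nonordinary
divisor. Igusa showed that its monodromy group is $\Zp^\times$ in
genus one \cite{Igusa}, and Ekedahl showed that it is $\GL_g(\Zp)$ in
genus $g$ \cite{Ekedahl}. Achter and Pries extended this to the
components of the $p$-rank strata \cite[Prop.~4.8]{AP}.

These $p$-adic results concern the abelianization of a much larger
object. The maximal pro-$p$ quotient of the fundamental group of an
ordinary curve of genus $g$ is a free pro-$p$ group $F$ of rank $g$,
and monodromy acts on all of it. There are two standard ways to study
such an action. One uses the homology of finite covers, and the other
uses the lower central series. We determine the image in both cases,
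once the genus is large enough.

Let $k$ be an algebraically closed field of characteristic $p>2$. Let
$P$ be a finite $p$-group, let $d(P)$ be its minimal number of
generators, and put $\Lambda=\Zp[P]$. Write $\cH^\ord_{g,P}$ for the
moduli stack of smooth ordinary pointed curves $(C,s)$ of genus $g$,
equipped with a connected \'etale $P$-cover $Y\to C$ and a point of
the fiber $Y_s$. The relative \'etale homology $H=H_1(Y,Y_s;\Zp)$ is a
free $\Lambda$-module of rank $g$. The kernel of the boundary map
$\partial:H\to\Lambda$ is the \'etale Tate module $T_p\Jac(Y)$.
Monodromy takes values in
\[
 \cA=\{\alpha\in\Aut_\Lambda(H):\partial\alpha=\partial\},
\]
and there is a determinant $\det:\cA\to K_1(\Lambda)$. Inversion in
$P$ induces an involution of $K_1(\Lambda)$, whose fixed subgroup we
denote by $K_1(\Lambda)^+$.

\medskip
\noindent\textbf{Theorem~\ref{thm:covers} (Monodromy of $p$-covers).}
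\emph{If $g\geq d(P)+2$, then $\cH^\ord_{g,P}$ is irreducible, and its
monodromy group on $H$ is}
\[
 \bigl\{\alpha\in\cA:\det\alpha\in P^\ab\cdot K_1(\Lambda)^+\bigr\}.
\]

This is an equality of $p$-adic groups, and the bound on the genus
does not involve the order of $P$. For $P=1$ the group is
$\GL_g(\Zp)$. In general the components of the Igusa tower over
$\cH^\ord_{g,P}$ form a torsor under a group isomorphic to
$SK_1(\Lambda)\times\Zp^{(c-1)/2}$, where $c$ is the number of
conjugacy classes of $P$. The Frobenius classes of $P$-covers over
large finite fields are equidistributed in the group of the theorem
(Corollary~\ref{cor:igusa}).

The condition on the determinant has an arithmetic meaning. For a
cover over a finite field and a nontrivial irreducible character
$\chi$ of $P$, let $u(\chi)$ be the product of the reciprocal roots of
the Artin $L$-function that are $p$-adic units. The functional
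equation and the formula for its constant imply that
$u(\chi)/u(\chi^\vee)$ is a root of unity. Theorem~\ref{thm:covers}
says that an integral form of this relation is the only constraint on
monodromy.

For the second result, let $\Gamma_g\subseteq\Aut(F)$ be the monodromy
group of the universal ordinary pointed curve. Put $T=F^\ab$, and let
$L=\bigoplus L_j$ be the free Lie algebra on $T$ over $\Zp$. The lower
central series of $F$ filters $\Aut(F)$, with graded pieces $\GL(T)$
and $\fd_j=\Hom(T,L_{j+1})$ for $j\geq1$. Let $\fg_j\subseteq\fd_j$ be
the corresponding graded piece of $\Gamma_g$. Let $C_j$ be the module
of cyclic words of length $j$ in $T$, and let $C_j^\pm$ be the
eigenspaces of $v_1\cdots v_j\mapsto(-1)^jv_j\cdots v_1$. There is a
trace map $\Tr:\fd_j\to C_j$, which refines the trace of Morita
\cite{Morita,Satoh,ES}.

\medskip
\noindent\textbf{Theorem~\ref{thm:nilpotent} (Nilpotent monodromy).}
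\emph{One has $\fg_1=\fd_1$. If $j\geq2$ and $g\geq3j+2$, then}
\[
 \fg_j=\Tr^{-1}(C_j^+),\qquad \fd_j/\fg_j\cong C_j^-.
\]

Over the complex numbers, the monodromy on the homology of unramified
covers was studied by Looijenga \cite{Looijenga} and by Grunewald,
Larsen, Lubotzky, and Malestein \cite{GLLM}. Grunewald and Lubotzky
treated the analogous representations of the automorphism group of a
discrete free group \cite{GL}, and we use their device of redundant
generators. The reflection of cyclic words occurs in Conant's work on
the Johnson cokernel \cite{Conant}. In characteristic $p$, Cais and
Ulmer used cohomology relative to a fiber to study the $p$-torsion of
the Jacobian of an unramified $\Z/p\Z$-cover \cite{CU}.

The proof of Theorem~\ref{thm:covers} has three parts. In
Section~\ref{sec:duality} we lift to characteristic zero and derive
the condition on the determinant from Poincar\'e duality. In
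Section~\ref{sec:determinant-one} we show that stable curves with
rational components account for every automorphism of determinant one.
The main task is then to realize every self-dual determinant.
Rational curves and Igusa's theorem do not suffice for this. For
$P=\Z/p\Z$ they give only scalars and cyclotomic units in
$\Zp[\zeta_p]^\times$, and these fail to generate the real local units
when $p$ is irregular \cite[Ch.~8]{Washington}. In
Section~\ref{sec:degeneration} we compute, to first order, the
equivariant Hasse--Witt determinant of a cycle of supersingular
elliptic curves. Its logarithmic derivative gives independent
Artin--Schreier characters of inertia. In
Section~\ref{sec:monodromy-theorem} we use the integral logarithm of
Oliver and Taylor to pass from this calculation modulo $p$, for cyclic
groups, to the integral statement for all $P$.
Section~\ref{sec:nilpotent} deduces Theorem~\ref{thm:nilpotent} with
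the help of a theorem of Satoh and Darn\'e.

We do not treat $p=2$ or $g<d(P)+2$, and the two theorems do not
determine the whole group $\Gamma_g$ for a fixed $g\geq2$.

\section{Moduli spaces and monodromy}
\label{sec:moduli}

Throughout, $k$ is algebraically closed of characteristic $p>2$, and
moduli stacks are taken over $k$ unless stated otherwise. Let $F=F_g$
be the free pro-$p$ group on $x_1,\ldots,x_g$, and let
$F^\disc\subset F$ be the discrete free group on these generators.

\subsection{The ordinary locus}

For a stable pointed curve $(C,s)$ of genus $g\geq1$ over an
algebraically closed extension of $k$, let $\pi(C,s)$ be the maximal
pro-$p$ quotient of its \'etale fundamental group. The Artin--Schreier
sequence gives $H^2(C,\F_p)=0$. Hence $\pi(C,s)$ is free pro-$p$, of
rank $\dim H^1(C,\F_p)$. The curve is \emph{ordinary} if Frobenius is
bijective on $H^1(C,\mathcal O_C)$, or equivalently if this rank is
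$g$. Ordinary curves form a dense open substack $\Mbar^\ord_{g,1}$ of
the smooth irreducible stack $\Mbar_{g,1}$.

For a finite $p$-group $P$, the sets $\Hom(\pi(C,s),P)$ are the stalks
of a constructible sheaf on $\Mbar_{g,1}$
\cite[Exp.~XII, 5.1 and Exp.~XIV, 1.1]{SGA4}. Its specialization maps
are injective, because specialization of fundamental groups is
surjective \cite[Exp.~X, \S2]{SGA1}. On the ordinary locus all its
stalks have $|P|^g$ elements, so it is locally constant there. Passing
to the limit over the finite characteristic quotients of $F$, we
obtain an $\Aut(F)$-torsor
\[
 \cB_g\longrightarrow\Mbar^\ord_{g,1}
\]
whose fiber at $(C,s)$ is the set of ordered bases of $\pi(C,s)$. If a
basis is used to identify $\pi(C,s)$ with $F$, the monodromy group is
the stabilizer of the connected component of $\cB_g$ containing that
basis. Since the base is normal, this group does not change when we
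restrict to the smooth curves or to the generic point.

\subsection{Rational curves and Nielsen transformations}

If every component of $C$ is rational, then $\pi(C,s)$ is the pro-$p$
completion of the fundamental group of the dual graph, based at the
vertex carrying $s$. In particular $C$ is ordinary. We call a basis of
the fundamental group of the graph an \emph{integral basis} of
$\pi(C,s)$.

\begin{lemma}
\label{lem:nielsen}
All integral bases lie in one connected component $\cB_g^0$ of
$\cB_g$. Its stabilizer $\Gamma_g$ contains $\Aut(F^\disc)$.
\end{lemma}

\begin{proof}
Smoothing a node that joins two different components contracts an edge
of the dual graph, and the specialization isomorphism is the one
induced by this contraction. By contracting a spanning tree, we join
any integral basis to one on an irreducible rational curve. The
irreducible rational curves are parametrized by the connected scheme
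$\cM_{0,2g+1}$, over which the dual graph is constant. Let $\cB_g^0$
be the component containing the basis given by its $g$ oriented loops.
Relabeling the $2g$ glued points shows that $\cB_g^0$ contains this
basis for every ordering and orientation of the loops. Thus its
stabilizer contains the signed permutations of $x_1,\ldots,x_g$.

For $g\geq2$, consider the graph with three edges $e_1,e_2,e_3$ from
the base vertex to a second vertex, and $g-2$ loops at the base
vertex. Contracting $e_1$ gives the loops $x_1=e_2e_1^{-1}$ and
$x_2=e_3e_1^{-1}$. Contracting $e_2$ gives the loops $x_1^{-1}$ and
$x_2x_1^{-1}$. Both resulting bases lie in $\cB_g^0$. The automorphism
relating them, together with the signed permutations, generates
$\Aut(F^\disc)$. This proves both assertions.
\end{proof}

From now on we identify $\pi(C,s)$ with $F$ only by means of bases in
$\cB_g^0$. The monodromy group is then the closed subgroup $\Gamma_g$.
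Igusa's theorem states that $\Gamma_1=\Zp^\times$; see \cite{Igusa} or
\cite[\S12.6]{KM}.

\begin{lemma}
\label{lem:clutching}
Let $1\leq h<g$ and $\varphi\in\Gamma_h$. The automorphism of $F_g$
that acts as $\varphi$ on $h$ of the generators and fixes the others
belongs to $\Gamma_g$.
\end{lemma}

\begin{proof}
Fix an irreducible rational curve of genus $g-h$ with two smooth
points and an integral basis. Glue the first point to the marked point
of a varying ordinary curve of genus $h$, and mark the second. By van
Kampen's theorem, this defines an $\Aut(F_h)$-equivariant morphism
$\cB_h\to\cB_g$. It takes integral bases to integral bases, and so
takes $\cB_h^0$ into $\cB_g^0$. The choice of the $h$ generators does
not matter, by Lemma~\ref{lem:nielsen}.
\end{proof}

\subsection{Covers and Fox matrices}
\label{subsec:fox}

Let $P$ be a finite $p$-group and put $\Lambda=\Zp[P]$. The stack
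$\cH^\ord_{g,P}$ is finite \'etale over the stack of smooth ordinary
pointed curves. Its fiber is the set of surjections $\rho:F\to P$. If
$g>d(P)$, then $\Aut(F^\disc)$ acts transitively on this set, by
Dunwoody's theorem for solvable groups \cite{Dunwoody}. In that case
$\cH^\ord_{g,P}$ is smooth and connected by Lemma~\ref{lem:nielsen}.
Its monodromy group on $F$ is
\[
 \Gamma_{g,\rho}=\{\varphi\in\Gamma_g:\rho\varphi=\rho\}.
\]

Let $I_F$ be the augmentation ideal of $\Zp[[F]]$. The module
$H=H_1(Y,Y_s;\Zp)$, defined as the $\Zp$-dual of relative \'etale
cohomology, is $\Lambda\otimes_{\Zp[[F]]}I_F$. It is free on the
elements $1\otimes(x_i-1)$, and we write its elements as row vectors.
The boundary map is right multiplication by the column
$\partial=(\rho(x_i)-1)_i$, and its kernel is $(\ker\rho)^\ab$. An
automorphism $\varphi$ with $\rho\varphi=\rho$ acts on $H$ through its
Fox matrix
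\[
 J(\varphi)=\Bigl(\rho\Bigl(
 \frac{\partial\varphi(x_i)}{\partial x_j}\Bigr)\Bigr)_{i,j}.
\]
We identify $\cA$ with $\{A\in\GL_g(\Lambda):A\partial=\partial\}$.
This reverses the order of multiplication, which has no effect on
images or determinants. The monodromy group on $H$ is
$J(\Gamma_{g,\rho})$.

\subsection{Determinants over the group ring}
\label{subsec:K1}

The ring $\Lambda$ is local, with maximal ideal $\fm$ and residue
field $\F_p$. Consequently $K_1(\Lambda)$ is the abelianization of
$\Lambda^\times$. For $n\geq2$, the kernel of
$\det:\GL_n(\Lambda)\to K_1(\Lambda)$ is the group $E_n(\Lambda)$
generated by the elementary matrices $E_{ij}(\lambda)$
\cite[\S2.2]{Rosenberg}. With its quotient topology, $K_1(\Lambda)$ is
the product of $\mu_{p-1}$ and a finitely generated $\Zp$-module
\cite[Ch.~2]{Oliver}.

Write $\lambda\mapsto\bar\lambda$ for the anti-involution of $\Lambda$
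that inverts the elements of $P$. It induces an involution of
$K_1(\Lambda)$, which corresponds to conjugate transposition of
matrices. Since $p$ is odd,
\[
 K_1(\Lambda)=K_1(\Lambda)^+\times K_1(\Lambda)^-.
\]
Here the first factor is the fixed subgroup, and the second is the
$(-1)$-eigenspace of the pro-$p$ part. The second factor contains
$P^\ab$.

Let $\Cl(P)$ be the set of conjugacy classes of $P$, and let $\psi$ be
the linear endomorphism $[a]\mapsto[a^p]$ of $\Q_p[\Cl(P)]$. We use
the following results of Oliver and Wall
\cite[Thms.~6.2, 6.6, 7.3 and~8.6]{Oliver}. The integral logarithm
$\Log=(1-\psi/p)\circ\log$ fits into an exact sequence
\begin{equation}
\label{eq:oliver}
 1\longrightarrow\mu_{p-1}\times P^\ab\times SK_1(\Lambda)
 \longrightarrow K_1(\Lambda)
 \xrightarrow{\ \Log\ }\Zp[\Cl(P)]
 \xrightarrow{[a]\mapsto a}P^\ab\longrightarrow1,
\end{equation}
and the involution acts on the finite group $SK_1(\Lambda)$ by
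inversion. The defining formula shows that $\Log$ commutes with the
involution and with homomorphisms of $p$-groups. Taking invariants
gives an isomorphism
\begin{equation}
\label{eq:log-plus}
 \Log:K_1(\Lambda)^+/\mu_{p-1}\xrightarrow{\ \sim\ }\Zp[\Cl(P)]^+.
\end{equation}

\section{Duality and the determinant}
\label{sec:duality}

In this section $g\geq2$. Let $\widetilde F$ be the free profinite
group on $a_1,b_1,\ldots,a_g,b_g$, and put $r=\prod_i[a_i,b_i]$. The
automorphisms of the underlying discrete free group that fix $r$ form
the mapping class group of a surface with one boundary component. Let
$\widetilde\Gamma$ be their closure in $\Aut(\widetilde F)$.

\subsection{Lifting to characteristic zero}

\begin{lemma}
\label{lem:lifting}
There is a surjection $\spe:\widetilde F\to F$ with $\spe(r)=1$ such
that every $\varphi\in\Gamma_g$ satisfies
$\varphi\circ\spe=\spe\circ\tilde\varphi$ for some
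$\tilde\varphi\in\widetilde\Gamma$.
\end{lemma}

\begin{proof}
Let $W$ be the ring of Witt vectors of $k$, and let $\Omega$ be an
algebraic closure of $W[1/p]$. Let $K$ and $\kappa$ be the function
fields of $\cM_{g,1}$ over $\Omega$ and over $k$. The special fiber of
$\cM_{g,1/W}$ defines a discrete valuation with residue field
$\kappa$. Extend it to $\overline K$. Finite extensions of $W[1/p]$
are totally ramified, so the residue field of $K$ is still $\kappa$.
The decomposition group in $\operatorname{Gal}(\overline K/K)$
therefore surjects onto the absolute Galois group of $\kappa$, and
hence onto $\Gamma_g$.

The universal curve has good reduction at this valuation. Its
specialization map
\[
 \pi_1(C_{\overline K},s)\longrightarrow\pi(C_{\bar\kappa},s)=F
\]
is surjective and equivariant for the decomposition group. By
comparison with the complex moduli space, the source may be identified
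with $\widetilde F/\langle\!\langle r\rangle\!\rangle$ in such a way
that $\pi_1(\cM_{g,1/\Omega})$ acts through the closure of the pointed
mapping class group. By compactness, this closure is the image of
$\widetilde\Gamma$.
\end{proof}

\subsection{The intersection form}

The form in the next proof is a version of the equivariant
intersection form of a surface; compare \cite{Papa}. We construct it
directly.

\begin{proposition}
\label{prop:duality}
For every surjection $\rho:F\to P$ onto a finite $p$-group and every
$\varphi\in\Gamma_{g,\rho}$, one has
$\det J(\varphi)\in P^\ab\cdot K_1(\Lambda)^+$.
\end{proposition}

\begin{proof}
Choose $\tilde\varphi$ as in Lemma~\ref{lem:lifting}, and put
$\tilde\rho=\rho\circ\spe$. Then $\tilde\rho\tilde\varphi=\tilde\rho$.
Let $Z$ be the right $\Lambda$-module of continuous maps
$f:\widetilde F\to\Lambda$ with $f(vw)=f(v)+\tilde\rho(v)f(w)$.
Evaluation on the generators identifies $Z$ with $\Lambda^{2g}$, and
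pullback by $\tilde\varphi$ acts by the Fox matrix $J(\tilde\varphi)$.
The maps that factor through $F$ form a free submodule $N$ of rank
$g$, on which pullback acts by $J(\varphi)$. Modulo $\fm$, the
inclusion of $N$ is the injection
$\Hom(F,\F_p)\to\Hom(\widetilde F,\F_p)$. Thus $N$ is a direct summand
of $Z$.

For $f\in Z$, put $f^\dagger(w)=\overline{f(w^{-1})}$, so that
$f^\dagger(vw)=f^\dagger(v)\tilde\rho(w)+f^\dagger(w)$. Given
$f,f'\in Z$, freeness of $\widetilde F$ gives a homomorphism of the
form
\begin{equation}
\label{eq:heisenberg}
 w\longmapsto
 \begin{pmatrix}
 1&f^\dagger(w)&c(w)\\ 0&\tilde\rho(w)&f'(w)\\ 0&0&1
 \end{pmatrix},
\end{equation}
with arbitrary values of $c$ on the generators. Put $B(f,f')=c(r)$.
Changing these values multiplies the images of the generators by
central matrices. As $r$ is a product of commutators, $B(f,f')$ does
not depend on the choice.

Taking $c=0$ on the generators shows that $B$ is biadditive and that
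$B(f\lambda,f'\mu)=\bar\lambda B(f,f')\mu$. Modulo $\fm$, it is
\[
 -\sum_i\bigl(f(a_i)f'(b_i)-f(b_i)f'(a_i)\bigr),
\]
so $B$ is perfect. Composing \eqref{eq:heisenberg} with
$\tilde\varphi$, which fixes $r$, shows that $B$ is invariant under
pullback. Finally, the matrices in \eqref{eq:heisenberg} lie in a
pro-$p$ group. If $f,f'\in N$, we may therefore choose the
homomorphism to factor through $F$, and then $B(f,f')=0$.

It follows that $B$ induces an invariant perfect pairing between $N$
and $Z/N$. If $\tau=\det J(\varphi)$, the determinant on $Z/N$ is
$\bar\tau^{-1}$. Hence
\[
 \det J(\tilde\varphi)=\tau\bar\tau^{-1}.
\]
For an elementary Nielsen transformation, the Fox matrix evaluated at
any homomorphism to $P$ has determinant in $\pm P^\ab$. By the chain
rule, the same holds for every automorphism of the discrete free
group. By continuity it holds for $\tilde\varphi$. Thus the square of
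the minus component of $\tau$ lies in
$\pm P^\ab\cap K_1(\Lambda)^-=P^\ab$. Since $p$ is odd, the minus
component itself lies in $P^\ab$.
\end{proof}

\section{Automorphisms of determinant one}
\label{sec:determinant-one}

The following is an exact $p$-adic counterpart of the result of
Grunewald and Lubotzky \cite{GL} on redundant presentations.

\begin{proposition}
\label{prop:det-one}
If $g\geq d(P)+2$, then $J(\Gamma_{g,\rho})$ contains the kernel of
$\det:\cA\to K_1(\Lambda)$.
\end{proposition}

\begin{proof}
Put $d=d(P)$ and $n=g-d\geq2$. By Subsection~\ref{subsec:fox}, we may
assume that $\rho(x_i)=1$ for $i>d$. Then
$\ker\partial=R\oplus\Lambda^n$, where $R\subset\Lambda^d$ is a left
submodule. An invertible matrix $A$ belongs to $\cA$ exactly when the
rows of $A-1$ lie in $R\oplus\Lambda^n$. The elements $\rho(x_i)-1$
for $i\leq d$ generate the augmentation ideal minimally, so the
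entries of the vectors in $R$ lie in $\fm$.

We use blocks of sizes $d$ and $n$. Let $\cE\subseteq\cA$ be generated
by $\diag(1,E_n(\Lambda))$ and the matrices
\[
 U(X)=\begin{pmatrix}1&X\\0&1\end{pmatrix},\qquad
 V(Y)=\begin{pmatrix}1&0\\Y&1\end{pmatrix},
\]
where $X$ is arbitrary and the rows of $Y$ lie in $R$.

\smallskip
\noindent\emph{Step 1: The group $\cE$ consists of monodromy
transformations.}
Let $j>d$ and $i\neq j$, and let $w$ be a word in $x_1,\ldots,x_d$
that does not involve $x_i$. The automorphism
$x_i\mapsto wx_jw^{-1}x_i$ has Fox matrix $E_{ij}(\rho(w))$. The image
$J(\Gamma_{g,\rho})$ is closed. By Lemma~\ref{lem:nielsen}, it
therefore contains $E_{ij}(\lambda)$ for $i,j>d$ and all
$\lambda\in\Lambda$, and $E_{ij}(1)$ for $i\leq d<j$. Since $n\geq2$,
the relation $[E_{il}(1),E_{lj}(\lambda)]=E_{ij}(\lambda)$ gives every
$U(X)$. If $w$ is a word in $x_1,\ldots,x_d$ with $\rho(w)=1$, the
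automorphism $x_j\mapsto wx_j$ adds the vector of Fox derivatives of
$w$ to row $j$. These vectors are dense in $R$, so we also obtain
every $V(Y)$.

\smallskip
\noindent\emph{Step 2: Reduction to the last $n$ coordinates.}
The group $\cD=\diag(1,\GL_n(\Lambda))$ normalizes $\cE$. We claim
that the group $\cE\cD$ is all of $\cA$. Let
$A=\left(\begin{smallmatrix}A_0&X\\Y&D\end{smallmatrix}\right)\in\cA$.
Since $Y\equiv0$ modulo $\fm$, the block $D$ is invertible, and
\begin{equation}
\label{eq:schur}
 U(-XD^{-1})\,A\,V(-D^{-1}Y)=\diag(A_0-XD^{-1}Y,\,D).
\end{equation}
It thus suffices to treat $\diag(A',1)$, where the rows of $A'-1$ lie
in $R$.

Let $u_i$ be the $i$th standard column of length $d$, and let $z_i$ be
row $i$ of $A'-1$. Right multiplication by $1-u_i(A'_{ii})^{-1}z_i$
turns row $i$ of $A'$ into row $i$ of the identity. It does not change
any other row that already agrees with the identity. We may therefore
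assume that $A'=1+uz$, with $u=u_i$ and $z\in R$. Put
$v=-(1+zu)^{-1}z\in R$. In the coordinates $1,\ldots,d+1$, apply
\eqref{eq:schur} to
\[
 V(v)U(u)=\begin{pmatrix}1&u\\v&1+vu\end{pmatrix}\in\cE.
\]
As $-(1+vu)^{-1}v=z$, the result is $\diag(1+uz,1+vu)\in\cE$. This
proves the claim.

Now let $A\in\cA$ have determinant one, and write
$A=E\cdot\diag(1,D)$ with $E\in\cE$. Then $\det D=1$, so
$D\in E_n(\Lambda)$ and $A\in\cE$.
\end{proof}

\section{A degeneration in genus two}
\label{sec:degeneration}

Let $G=\langle a\rangle$ be cyclic of order $N=p^m>1$, and define
$\rho:F_2\to G$ by $\rho(x_1)=a$ and $\rho(x_2)=1$. Put
\[
 S_G=\det J(\Gamma_{2,\rho})\subseteq\Zp[G]^\times.
\]
The involution gives a decomposition
$\F_p[G]^\times=\F_p^\times\times U^+\times U^-$, where $U^\pm$ are
the eigenspaces in the group of units of augmentation one. The goal of
this section is the following statement.

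\begin{proposition}
\label{prop:genus-two}
Reduction modulo $p$, followed by projection, maps $S_G$ onto $U^+$.
\end{proposition}

\subsection{A cycle of supersingular elliptic curves}

Let $E$ be a supersingular elliptic curve over $k$, with origin $o$.
Let $f$ be a germ of a rational function with a simple pole at $o$.
Its polar part spans $H^1(E,\mathcal O_E)$, which is killed by
Frobenius. There is therefore a function $h$, regular away from $o$,
such that $h-f^p$ is regular at $o$. The differential $\omega=dh$ is
regular everywhere. It is nonzero, since otherwise $h$ would be the
$p$th power of a function of degree one. Thus $\omega$ has no zeros,
and $h$ has $p\geq3$ distinct zeros. Choose three of them, and call
them $s$, $b_+$, and $b_-$.

Identifying $b_+$ with $b_-$ gives a stable pointed curve $(C_0,s)$ of
genus two. Take copies $E_i$ of $E$ for $i\in\Z/N\Z$, and glue the
point $b_+$ of $E_i$ to the point $b_-$ of $E_{i+1}$. The resulting
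curve $Y_0$ is an \'etale $G$-cover of $C_0$, on which $a$ shifts the
index by one.

Let $(C,s)$ be a deformation of $(C_0,s)$ over a complete noetherian
local $k$-algebra $R$ with residue field $k$. The cover deforms
uniquely to $Y\to C$. Put
\[
 M=H^1\bigl(Y,\mathcal O_Y(-Y_s)\bigr).
\]
Since $Y\to C$ is a $G$-torsor, an affine cover of $C$ computes this
cohomology by a complex of flat $R[G]$-modules. Modulo the maximal
ideal of $R[G]$, the complex computes the cohomology of
$\mathcal O_{C_0}(-s)$, which has $h^0=0$ and $h^1=2$. Thus $M$ is
free of rank two over $R[G]$, and its formation commutes with base
change.

Let $\sigma$ be the endomorphism of $R[G]$ that is Frobenius on $R$
and the identity on $G$. The $p$th power map induces a $\sigma$-linear
endomorphism $\Phi$ of $M$. On the special fiber, normalization gives
an exact sequence
\[
 0\longrightarrow\bigoplus_{\text{nodes}}k\longrightarrow M_0
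 \xrightarrow{\ \nu\ }\bigoplus_iH^1(E_i,\mathcal O_{E_i})
 \longrightarrow0,
\]
whose outer terms are free of rank one over $k[G]$. Let $e_1\in M_0$
be the class of $1$ at one node. Let $e_2$ be the class of the polar
part $f$ at the origin $o_0$ of $E_0$. These form a basis of $M_0$,
and $\Phi e_1=e_1$. Let $h_0$ be the function that equals $h$ on $E_0$
and zero on the other components. By the choice of $s$ and $b_\pm$, it
is a section of $\mathcal O_{Y_0}(-Y_s)$ away from $o_0$. Its polar
part is that of $f^p$, so $\Phi e_2=0$.

Lift $e_1,e_2$ to a basis of $M$, and let $\Theta\in R[G]$ be the
determinant of $\Phi$ in this basis. It vanishes on the special fiber.
Its augmentation $\aug\Theta\in R$ is the Hasse--Witt determinant of
$C$.

\subsection{The Hasse--Witt determinant to first order}

For a deformation $\xi$ of $(C_0,s)$ over
$k[\epsilon]/(\epsilon^2)$, write $\Theta=\epsilon\,\theta(\xi)$. Then
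$\theta$ is the linear term of $\Theta$ on the universal deformation
space, so it is a $k$-linear map to $k[G]$.

\begin{lemma}
\label{lem:first-order}
The image of $\theta$ contains $1$ and $a+a^{-1}$.
\end{lemma}

\begin{proof}
In a first-order deformation we have $\Phi e_2=\epsilon\mu$ for some
$\mu\in M_0$, which does not depend on the lift of $e_2$. Since
$\Phi e_1\equiv e_1$, expansion of the determinant gives
\[
 \nu(\mu)=\theta(\xi)\,\nu(e_2).
\]

First take a nontrivial deformation of the elliptic curve $E$, lift
the three points, and keep the node. The map $\nu$ extends to this
deformation and commutes with Frobenius. The Hasse invariant has
simple zeros \cite[Thm.~12.4.3]{KM}, so $\theta(\xi)\in k^\times$.

Next we smooth the node. Let $u$ and $v$ be the local parameters given
by $h$ at $b_+$ and $b_-$. Glue
$k[\epsilon][[u,v]]/(\epsilon^2,uv-\epsilon)$ to the trivial
deformation of the smooth locus of $C_0$. The gluing sends $v$ to
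$\epsilon/u$ on the first branch and $u$ to $\epsilon/v$ on the
second. Lift $e_2$ by the same polar part $f$.

The complement of the points $o_i$ in $Y_0$ is affine, so $h_0$ lifts
there to a section $\tilde h$ of $\mathcal O_Y(-Y_s)$. Away from the
nodes, write $\tilde h=h_0+\epsilon h_1$. The polar parts of
$\tilde h$ represent zero in $M$. Hence $\mu$ is represented by the
polar parts of $-h_1$ at the points $o_i$.

At the node between $E_0$ and $E_1$, the function $\tilde h-u$ is
$\epsilon$ times a regular function. Thus $h_1$ is regular at this
point of $E_0$ and has polar part $1/v$ at this point of $E_1$.
Similarly, at the node between $E_{-1}$ and $E_0$, it has polar part
$1/u$ on $E_{-1}$ and is regular on $E_0$. It is regular on both
branches at every other node. The form $\omega$ equals $du$ at $b_+$
and $dv$ at $b_-$, so the residue theorem on $E_i$ gives
\[
 \Res_{o_i}(-h_1\omega)=
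 \begin{cases}1,&i=\pm1,\\0,&\text{otherwise}.\end{cases}
\]
Residue against $\omega$ identifies $H^1(E_i,\mathcal O_{E_i})$ with
$k$. Therefore $\theta(\xi)=(a+a^{-1})/\Res_o(f\omega)$.
\end{proof}

By the lemma, $\aug\Theta$ is part of a system of coordinates on the
universal deformation space of $(C_0,s)$. There is also a tangent
vector $\xi$ with $\theta(\xi)=a+a^{-1}-2$, and this coordinate has
derivative zero along $\xi$. We may therefore choose a deformation
over $k[[t]]$, with tangent vector $\xi$, such that $\aug\Theta=t^2$.
Its generic fiber is ordinary, and
\begin{equation}
\label{eq:Psi}
 \Psi:=\frac{\Theta}{\aug\Theta}
 =\frac{a+a^{-1}-2}{t}+\Psi_0,
 \qquad\Psi_0\in k[[t]][G],\quad\aug\Psi_0=1.
\end{equation}

\subsection{The action of inertia}

\begin{proof}[Proof of Proposition~\ref{prop:genus-two}]
Use the deformation just chosen. Put $K=k((t))$, and let $I$ be its
absolute Galois group. The cover $Y$ and the points of $Y_s$ are
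defined over $K$. Since $2>d(G)$, we may choose a basis in $\cB_2^0$
in which the cover of the geometric generic fiber is given by $\rho$.
Then $I$ acts on $F_2$ through $\Gamma_{2,\rho}$. Let
\[
 \delta:I\longrightarrow\F_p[G]^\times
\]
be the determinant of its action on $H^1(Y_{\overline K},Y_s;\F_p)$.
This module is dual to $H/pH$. It therefore suffices to show that
$\delta(I)$ projects onto $U^+$.

By the Artin--Schreier sequence and ordinarity,
$H^1(Y_{\overline K},Y_s;\F_p)$ is the module of $\Phi$-fixed vectors
in $M\otimes K^{\mathrm{sep}}$, and it contains a basis of the latter.
Write a generator of its second exterior power over $\F_p[G]$ as
$y_0\,e_1\wedge e_2$, with $y_0\in K^{\mathrm{sep}}[G]^\times$. Then
$\sigma(y_0)\Theta=y_0$, and $\gamma y_0=\delta(\gamma)y_0$ for
$\gamma\in I$. The unit $y=\aug(y_0)/y_0$ satisfies
\begin{equation}
\label{eq:lang}
 \sigma(y)=\Psi y,\qquad
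 \gamma y=\aug(\delta(\gamma))\,\delta(\gamma)^{-1}y.
\end{equation}

Put $z=a-a^{-1}$. Then $\F_p[G]=\F_p[z]/(z^N)$, and $\bar z=-z$. For a
unit $w$ of $K^{\mathrm{sep}}[z]/(z^N)$, write
\[
 w^{-1}\,z\frac{dw}{dz}=\sum_{j=1}^{N-1}\ell_j(w)z^j.
\]
Each $\ell_j$ is a homomorphism that kills scalars, and it satisfies
$\ell_j(\sigma w)=\ell_j(w)^p$ and $\ell_j(\bar w)=(-1)^j\ell_j(w)$.
Equation~\eqref{eq:lang} gives
\[
 \ell_j(y)^p-\ell_j(y)=\ell_j(\Psi),\qquad
 \gamma\ell_j(y)=\ell_j(y)-\ell_j(\delta(\gamma)).
\]

We have $a+a^{-1}-2=z^2/(a+a^{-1}+2)\equiv z^2/4$ modulo $z^3$. By
\eqref{eq:Psi}, the coefficient $\ell_{2i}(\Psi)$ has a pole of order
at most $i$. Its term in $t^{-i}$ is the same as for $1+z^2/(4t)$,
namely $2(-1)^{i-1}(4t)^{-i}$. The order of the pole is thus exactly
$i$. Put
\[
 \Sigma=\{i:1\leq i\leq(N-1)/2,\ p\nmid i\}.
\]
A nontrivial $\F_p$-linear combination of the elements
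$\ell_{2i}(\Psi)$, for $i\in\Sigma$, has a pole of order prime to $p$.
It is therefore not of the form $w^p-w$ with $w\in K$. By
Artin--Schreier theory, the homomorphism
\[
 (\ell_{2i}\circ\delta)_{i\in\Sigma}:I\longrightarrow\F_p^\Sigma
\]
is surjective.

The maps $\ell_{2i}$ kill $\F_p^\times\times U^-$, so this surjection
factors through $U^+/(U^+)^p$. The group $U^+$ is generated by the
elements $1+z^{2i}$ with $1\leq i\leq(N-1)/2$. Since
$(1+z^{2i})^p=1+z^{2ip}$, those with $i\in\Sigma$ suffice. Hence
$U^+/(U^+)^p$ has dimension at most $|\Sigma|$, and $I$ maps onto it.
As $U^+$ is a finite abelian $p$-group, $I$ maps onto $U^+$.
\end{proof}

\section{Proof of the monodromy theorem}
\label{sec:monodromy-theorem}

\subsection{From reduction modulo $p$ to integral determinants}

Keep the notation of Section~\ref{sec:degeneration}. Let $S_G^+$ be
the projection of $S_G$ to the self-dual units $(\Zp[G]^\times)^+$,
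and let $G^p$ be the subgroup of $p$th powers in $G$.

\begin{lemma}
\label{lem:cyclic-log}
One has $\Zp[G]^+=\Log(S_G^+)+\Zp[G^p]^+$.
\end{lemma}

\begin{proof}
By \eqref{eq:log-plus}, the composite
\[
 (\Zp[G]^\times)^+\xrightarrow{\ \Log\ }\Zp[G]^+
 \longrightarrow\Zp[G]^+\big/\bigl(p\Zp[G]^++\Zp[G^p]^+\bigr)
\]
is surjective. It kills $\mu_{p-1}$. Every self-dual unit congruent to
$1$ modulo $p$ has the form $\exp(p\lambda)$ with
$\lambda\in\Zp[G]^+$, and
\[
 \Log\exp(p\lambda)=p\lambda-\psi(\lambda),\qquad
 \psi(\lambda)\in\Zp[G^p]^+.
\]
The composite kills these units too, and so factors through $U^+$. By
Proposition~\ref{prop:genus-two}, it is surjective on $S_G^+$. The
subgroup $\Log(S_G^+)$ is compact and hence a $\Zp$-submodule.
Nakayama's lemma completes the proof.
\end{proof}

\subsection{Monodromy of the universal cover with group $P$}

\begin{theorem}[Monodromy of $p$-covers]
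\label{thm:covers}
Let $k$ be algebraically closed of characteristic $p>2$, let $P$ be a
finite $p$-group, and let $g\geq d(P)+2$. Then $\cH^\ord_{g,P}$ is
irreducible, and for every surjection $\rho:F\to P$,
\[
 J(\Gamma_{g,\rho})
 =\bigl\{A\in\cA:\det A\in P^\ab\cdot K_1(\Lambda)^+\bigr\}.
\]
\end{theorem}

\begin{proof}
Irreducibility was proved in Subsection~\ref{subsec:fox}. Put
$S=\det J(\Gamma_{g,\rho})$. This closed subgroup of $K_1(\Lambda)$
does not depend on $\rho$, since two surjections differ by an element
of $\Aut(F^\disc)$, and such a change conjugates the Fox matrices. By
Propositions~\ref{prop:duality} and~\ref{prop:det-one}, it remains to
prove that $S$ contains $P^\ab\cdot K_1(\Lambda)^+$.

Choose $\rho$ with $\rho(x_g)=1$. For a word $w$ in the other
generators, the automorphism $x_g\mapsto wx_gw^{-1}$ has determinant
$\rho(w)$. For $u\in\Zp^\times$, the automorphism $x_g\mapsto x_g^u$
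has determinant $u$, and it lies in $\Gamma_g$ by Igusa's theorem and
Lemma~\ref{lem:clutching}. Thus $S$ contains $P^\ab$ and $\Zp^\times$.
By \eqref{eq:log-plus}, it now suffices to show that the
$\Zp$-module
\[
 V=\Log\bigl(S\cap K_1(\Lambda)^+\bigr)
\]
contains $[a]+[a^{-1}]$ for every $a\in P$.

We use induction on the order of $a$. The case $a=1$ holds because
$\Log(1+p)=(1-1/p)\log(1+p)$ is a unit of $\Zp$. Suppose that
$a\neq1$, and put $G=\langle a\rangle$. Since $g-2\geq d(P)$, we may
choose $\rho$ with $\rho(x_{g-1})=a$ and $\rho(x_g)=1$. Apply
Lemma~\ref{lem:clutching} to these two generators. It shows that $S$
contains the image of $S_G$ in $K_1(\Lambda)$. By
Proposition~\ref{prop:duality}, an element of $S_G$ differs from its
plus component by an element of $G$. Hence $S$ contains the image of
$S_G^+$, and $V$ contains the image of $\Log(S_G^+)$. By induction,
$V$ also contains the image of $\Zp[G^p]^+$.
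Lemma~\ref{lem:cyclic-log} gives $[a]+[a^{-1}]\in V$.
\end{proof}

The \emph{Igusa tower} over $\cH^\ord_{g,P}$ is the $\cA$-torsor of
trivializations of the pair $(H,\partial)$.

\begin{corollary}
\label{cor:igusa}
Assume that $g\geq d(P)+2$, and put $c=|\Cl(P)|$.
\begin{enumerate}
\item The connected components of the Igusa tower form a torsor under
\[
 K_1(\Lambda)^-/P^\ab\cong SK_1(\Lambda)\times\Zp^{(c-1)/2}.
\]
\item As the power $q$ of $p$ tends to infinity, the Frobenius
conjugacy classes of the points of $\cH^\ord_{g,P}(\F_q)$ become
equidistributed in the group of Theorem~\ref{thm:covers}, with respect
to Haar measure.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\rho(x_g)=1$, then $\diag(1,\ldots,1,u)\in\cA$ for every
$u\in\Lambda^\times$. The determinant is therefore surjective, and the
quotient of $\cA$ by the monodromy group is $K_1(\Lambda)^-/P^\ab$. No
nontrivial conjugacy class in a group of odd order is its own inverse.
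Hence $\Zp[\Cl(P)]^-$ has rank $(c-1)/2$, and \eqref{eq:oliver} gives
the isomorphism in~(1).

For~(2), all our stacks and local systems are defined over $\F_p$.
Glue three-pointed projective lines over $\F_p$ to obtain a stable
pointed curve of genus $g$. Every pointed \'etale cover of this curve
comes from its dual graph and is defined over $\F_p$. Frobenius thus
acts trivially on its group $\pi(C,s)$. The arithmetic and geometric
monodromy groups consequently agree. Now apply the Chebotarev density
theorem to each finite quotient.
\end{proof}

\section{Monodromy on nilpotent quotients}
\label{sec:nilpotent}

\subsection{The trace of a derivation}

Let $\gamma_jF$ be the closed lower central series of $F$, and let
$A(j)$ be the kernel of $\Aut(F)\to\Aut(F/\gamma_{j+1}F)$. Let $X_i$
be the class of $x_i$ in $T=F^\ab$. The Johnson homomorphism, which
sends $\varphi$ to the map $X_i\mapsto\varphi(x_i)x_i^{-1}$, is an
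isomorphism
\[
 A(j)/A(j+1)\xrightarrow{\ \sim\ }\fd_j=\Hom(T,L_{j+1}).
\]
It takes commutators to brackets of derivations. By definition,
$\fg_j$ is the image of $\Gamma_g\cap A(j)$.

For $\delta\in\fd_j$, write $\delta(X_i)=\sum_l\delta_{il}X_l$ in the
tensor algebra of $T$. Let $\Tr\delta$ be the image of
$\sum_i\delta_{ii}$ in the module $C_j$ of coinvariants of
$T^{\otimes j}$ under cyclic permutations. The Leibniz rule gives
\begin{equation}
\label{eq:cocycle}
 \Tr[\delta,\delta']=\delta(\Tr\delta')-\delta'(\Tr\delta).
\end{equation}
The involution $\overline{v_1\cdots v_j}=(-1)^jv_j\cdots v_1$ is the
antipode of the tensor algebra, so it commutes with derivations of
$L$. If $g>j$, the trace is surjective. Indeed, a word $v_1\cdots v_j$
in letters other than $X_i$ is the trace of the derivation that sends
$X_i$ to $[v_1,[v_2,\ldots,[v_j,X_i]\ldots]]$ and kills the other
letters.

Put $\IA_g=\Aut(F^\disc)\cap A(1)$, and let $\overline{\IA}_g$ be its
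closure. The automorphisms $x_i\mapsto x_lx_ix_l^{-1}$ and
$x_i\mapsto[x_l,x_m]x_i$ show that $\overline{\IA}_g$ maps onto
$\fd_1$. For $j\geq2$ and $g\geq j+2$, the Johnson image of the $j$th
term of the lower central series of $\IA_g$ is exactly the kernel of
the trace over $\Z$. This is due to Darn\'e \cite[\S2]{Darne}, who
extended Satoh's rational result \cite{Satoh}. In this range, it
follows that
\begin{equation}
\label{eq:darne}
 \text{the image of }\overline{\IA}_g\cap A(j)\text{ in }\fd_j
 \text{ contains }\ker\Tr.
\end{equation}

\begin{lemma}
\label{lem:trace-self-dual}
For $g\geq2$ and $j\geq2$, one has $\Tr(\fg_j)\subseteq C_j^+$.
\end{lemma}

\begin{proof}
Put $R=\Zp[[F]]/I_F^{j+1}$. We identify it with the truncated tensor
algebra by $x_i=1+X_i$. Let $\varphi\in\Gamma_g\cap A(j)$ have image
$\delta$. Its Fox matrix over $R$ is $1+(\delta_{il})$, with
determinant $1+\tau$, where $\tau=\sum_i\delta_{ii}$.

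Apply Proposition~\ref{prop:duality} to the image $P$ of $F$ in
$(R/p^nR)^\times$, and let $n$ tend to infinity. By compactness,
$1+\tau-\bar\tau$ is the product of the image of some $w\in F$ and an
element of the closed commutator subgroup of $R^\times$. By the
Baker--Campbell--Hausdorff formula, the logarithm is a continuous
homomorphism from the units of augmentation one to
$\bigoplus_{i=1}^jC_i\otimes\Q_p$. Thus
\[
 \Tr\delta-\overline{\Tr\delta}=\sum_in_i\log(1+X_i),
\]
where $\sum_in_iX_i$ is the class of $w$ in $T$. The terms of degree
one show that every $n_i$ vanishes. Since $C_j$ is torsion-free, the
assertion follows.
\end{proof}

\subsection{The commutative determinant}

Let $I$ now denote the augmentation ideal of
$\Zp[[T]]=\Zp[[X_1,\ldots,X_g]]$. For $\varphi\in A(1)$, let
$\Delta(\varphi)\in1+I$ be the determinant of its Fox matrix over
$\Zp[[T]]$. Let $\Delta^+(\varphi)$ be its plus component under the
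involution. Both maps are continuous homomorphisms, equivariant for
the action of $\Aut(F)$. If $\varphi\in A(j)$ has image $\delta$, then
\begin{equation}
\label{eq:Delta-trace}
 \Delta(\varphi)\equiv1+(\Tr\delta)^\ab\pmod{I^{j+1}},
\end{equation}
where $(\Tr\delta)^\ab$ is the image of $\Tr\delta$ in $\Sym^jT$. For
even $j$, the same congruence holds for $\Delta^+$.

\begin{lemma}
\label{lem:commutative}
Let $j\geq2$ be even, let $g\geq3j+2$, and let $\mu$ be a monomial of
degree $j$ in $X_1,\ldots,X_g$. There is $\varphi\in\Gamma_g\cap A(1)$
with $\Delta^+(\varphi)\equiv1+\mu$ modulo $I^{j+1}$.
\end{lemma}

\begin{proof}
We may assume that $\mu$ involves only $X_1,\ldots,X_j$. The unit
$u=1+(\mu+\bar\mu)/2$ is self-dual and congruent to $1+\mu$ modulo
$I^{j+1}$. Write the generators of $F_{j+2}$ as $x_1,\ldots,x_j,y,z$,
and consider the quotient $\Zp^j$ obtained by abelianizing and killing
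$y$ and $z$. Apply Theorem~\ref{thm:covers} to $(\Z/p^n\Z)^j$ for
every $n$. By compactness, some $\varphi_0\in\Gamma_{j+2}$ induces the
identity on $\Zp^j$ and has Fox matrix $\diag(1,\ldots,1,u)$ over
$\Zp[[\Zp^j]]$. Taking augmentations shows that $\varphi_0\in A(1)$.
The series $v=\Delta^+(\varphi_0)$ satisfies $v(x,1,1)=u$, where we
write $v=v(x,y,z)$.

Choose $2(j+1)$ generators $y_0,z_0,\ldots,y_j,z_j$ of $F_g$ other
than $x_1,\ldots,x_j$. For $B\subseteq\{0,\ldots,j\}$, put
\[
 v_B=v\Bigl(x,\prod_{b\in B}y_b,\prod_{b\in B}z_b\Bigr).
\]
If $B$ is nonempty, the arguments are part of a basis of $F^\disc$.
Lemmas~\ref{lem:nielsen} and~\ref{lem:clutching} then show that
$v_B\in\Delta^+(\Gamma_g\cap A(1))$. The product
\[
 \Pi=\prod_Bv_B^{(-1)^{|B|}},
\]
taken over all subsets, becomes $1$ when we set $y_b=z_b=1$ for any
one index $b$. Every monomial of $\Pi-1$ thus involves a variable from
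each of the $j+1$ pairs. Hence $\Pi\equiv1$ modulo $I^{j+1}$. This
expresses $v_\emptyset=u$, modulo $I^{j+1}$, as an element of
$\Delta^+(\Gamma_g\cap A(1))$.
\end{proof}

\subsection{The graded monodromy}

\begin{theorem}[Nilpotent monodromy]
\label{thm:nilpotent}
Let $k$ be algebraically closed of characteristic $p>2$. Then
$\fg_1=\fd_1$. If $j\geq2$ and $g\geq3j+2$, then
\[
 \fg_j=\Tr^{-1}(C_j^+),\qquad\fd_j/\fg_j\cong C_j^-.
\]
\end{theorem}

\begin{proof}
The first assertion holds because
$\overline{\IA}_g\subseteq\Gamma_g$. Let $\Gamma'$ be the kernel of
$\Delta^+$ on $\Gamma_g\cap A(1)$. It contains the commutators of
elements of $\Gamma_g\cap A(1)$. It also contains $\overline{\IA}_g$,
since for $\varphi\in\IA_g$ the determinant $\Delta(\varphi)$ is a
unit of $\Z[\Z^g]$ of augmentation one, and hence a group element.

Put $C_j^0=\ker(C_j^+\to\Sym^jT)$. The involution acts on $\Sym^jT$ by
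$(-1)^j$. Thus $C_j^0=C_j^+$ for odd $j$, and
$C_j^+/C_j^0\cong\Sym^jT$ for even $j$. Fix $g$. We prove the
following two statements by induction on $j$, for
$2\leq j\leq(g-2)/3$.
\begin{enumerate}
\item[(a)] The image of $\Gamma'\cap A(j)$ in $\fd_j$ contains
$\Tr^{-1}(C_j^0)$.
\item[(b)] One has $\fg_j=\Tr^{-1}(C_j^+)$.
\end{enumerate}

For~(a), it suffices by \eqref{eq:darne} to realize a set of traces
that spans $C_j^0$. There is nothing to do for $j=2$, since $C_2^0=0$.
For $j\geq3$, the module $C_j^0$ is spanned by the elements
$c+\bar c$, where $c=w[X_l,X_m]$ and $w$ is a word of length $j-2$.
Choose a letter $X_i$ that does not occur in $c$. Let $\delta\in\fg_1$
send $X_i$ to $[X_l,X_m]$ and kill the other letters. Its trace is
zero. By~(b) in degree $j-1$, there is $\delta'\in\fg_{j-1}$ with
trace $wX_i+\overline{wX_i}$. Equation~\eqref{eq:cocycle} gives
$\Tr[\delta,\delta']=c+\bar c$. This bracket is the image of a
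commutator in $\Gamma'\cap A(j)$, which proves~(a).

For odd $j$, statement~(b) follows from~(a) and
Lemma~\ref{lem:trace-self-dual}. For even $j$, we must also show that
each monomial $\mu\in\Sym^jT$ equals $(\Tr\delta)^\ab$ for some
$\delta\in\fg_j$. Choose $\varphi$ as in Lemma~\ref{lem:commutative}.
Multiplication by elements of $\Gamma'$ does not change
$\Delta^+(\varphi)$. Using $\overline{\IA}_g$, we first arrange that
$\varphi\in A(2)$. Suppose that $\varphi\in A(i)$ with $2\leq i<j$.
The trace of its image lies in $C_i^+$ by
Lemma~\ref{lem:trace-self-dual}. It lies in $C_i^0$: this is automatic
for odd $i$, and for even $i$ it follows from \eqref{eq:Delta-trace}
and $\Delta^+(\varphi)\equiv1$ modulo $I^j$. By~(a) in degree $i$, we
may multiply $\varphi$ by an element of $\Gamma'$ so that
$\varphi\in A(i+1)$. We eventually obtain $\varphi\in A(j)$, and
\eqref{eq:Delta-trace} shows that its image $\delta$ satisfies
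$(\Tr\delta)^\ab=\mu$. This proves~(b).

The description of $\fd_j/\fg_j$ follows from the surjectivity of the
trace.
\end{proof}

\end{document}
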